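\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{claim}{Claim}
\newcommand{\bound}{\textnormal{\texttt{bound}}}
\newcommand{\kpath}{\textnormal{$k$-\textsc{Path}}}
\newcommand{\kcycle}{\textnormal{$k$-\textsc{Cycle}}}

\title{Quasi-polynomial-sized linkage-mimicking networks\\ and Turing kernelization for $k$-Path}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that \kpath\ and \kcycle\ have deterministic Turing kernels of size $k^{O(\log k)}$ on general undirected graphs. Whether \kpath\ has a polynomial Turing kernel is a long-standing question in kernelization. Polynomial bounds are known for restricted graph classes, but for general graphs we are not aware of any earlier bound below $2^{O(k)}$. It follows that neither problem is WK[1]-hard, unless \textsc{Set Cover} parameterized by the universe size has a quasi-polynomial Turing kernel. This bears on a question of Hermelin, Kratsch, So\l tys, Wahlstr\"om and Wu [Algorithmica 2015], who proved the multicolored version WK[1]-complete.

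Our tool is a counterpart for disjoint paths of the vertex multicut-mimicking networks of Eiben, Sharma and Wahlstr\"om [arXiv 2026]. If a graph has at most $k$ terminals and no terminal-free path on $k$ vertices, then an induced subgraph on $k^{O(\log k)}$ vertices preserves, for every prescribed pairing of terminals, the maximum total length of disjoint paths realizing it. We also prove that such networks can require $k^{\Omega(\log\log k/\log\log\log k)}$ vertices.
\end{abstract}

\section{Introduction}\label{sec:intro}

A mimicking network is a small graph that answers the same queries about a set of terminals as a large one. For cut queries, such networks are a main source of kernels~\cite{KW20,Wah22}. Recently, Eiben, Sharma and Wahlstr\"om~\cite{ESW26} constructed networks on $k^{O(\log k)}$ vertices that preserve the minimum vertex multiway cut for every partition of $k$ terminals. This gave a quasi-polynomial kernel for \textsc{Vertex Multiway Cut}.

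This paper carries that programme from cuts over to paths. Wahlstr\"om~\cite{Wah24} showed that the maximum \emph{number} of disjoint paths between different parts of a terminal partition can be preserved in cubic size. We need to preserve which terminals are joined and how long the paths are. The motivation is the following problem.

\medskip
\noindent\fbox{\begin{minipage}{.96\textwidth}
\kpath\hfill\textbf{Parameter:} $k$\\
\textbf{Input:} An undirected graph $G$ and a positive integer $k$\\
\textbf{Question:} Does $G$ contain a \emph{$k$-path}, that is, a path on $k$ vertices?
\end{minipage}}
\medskip

\noindent In \kcycle\ one asks instead for a cycle on at least $k$ vertices.

Neither problem has a polynomial kernel unless $\mathrm{NP}\subseteq\mathrm{coNP}/\mathrm{poly}$~\cite{BDFH09,FS11}. The proof takes a disjoint union of many small instances, and this is no obstacle for an algorithm that may treat the instances one at a time. A \emph{Turing kernel of size $f(k)$} is a polynomial-time algorithm that decides the problem using an oracle for instances whose size and parameter are at most $f(k)$. Some problems have polynomial Turing kernels although they have no polynomial kernels~\cite{BFFLSV12}. For \kpath\ the matter has remained open.

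\begin{center}
\emph{How small can the queries of a Turing kernel for \kpath\ be on general graphs?}
\end{center}

\paragraph{Turing kernels for long paths.}
Color-coding~\cite{AYZ95} gives size $2^{O(k)}$, since any larger instance can be solved in polynomial time. Jansen~\cite{Jan17} obtained polynomial Turing kernels on planar, bounded-degree, claw-free and $K_{3,t}$-minor-free graphs. Jansen, Pilipczuk and Wrochna~\cite{JPW19} obtained one on graphs excluding a fixed topological minor. See Table~\ref{tab:comparison}.

On the negative side, Hermelin, Kratsch, So\l tys, Wahlstr\"om and Wu~\cite{HKSWW15} introduced the class WK[1] and conjectured that WK[1]-hard problems have no polynomial Turing kernels. Its complete problems include \textsc{Set Cover} parameterized by the universe size, \textsc{Connected Vertex Cover} and \textsc{Multicolored Path}. They asked whether \kpath\ is WK[1]-hard too.

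\begin{table}[ht]
\centering
\begin{tabular}{lll}
\hline
\textbf{Graph class} & \textbf{Size} & \textbf{Reference}\\
\hline
Planar, bounded-degree, claw-free, $K_{3,t}$-minor-free & $k^{O(1)}$ & \cite{Jan17}\\
Excluding a fixed topological minor & $k^{O(1)}$ & \cite{JPW19}\\
All graphs & $2^{O(k)}$ & \cite{AYZ95}\\
All graphs & $k^{O(\log k)}$ & Theorem~\ref{thm:path}\\
\hline
\end{tabular}
\caption{Turing kernels for \kpath. In the first two rows the exponent depends on the class.}
\label{tab:comparison}
\end{table}

\paragraph{Our result: Linkage-mimicking networks of quasi-polynomial size.}
Let $(G,T)$ be a \emph{terminal network}, that is, a graph $G$ with a set $T\subseteq V(G)$. Let $*$ be a blank symbol. For $a,b\in T\cup\{*\}$, a \emph{strand of type $(a,b)$} is a path in $G-T$ whose first vertex is adjacent to $a$ and whose last vertex is adjacent to $b$. The label $*$ imposes no condition, and the path may be a single vertex.

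A \emph{pattern} is a sequence of types. A \emph{linkage} with pattern $\pi$ is a sequence of vertex-disjoint strands having these types, and its \emph{length} is its total number of vertices. Let $\lambda_G(\pi)$ be the maximum length of a linkage with pattern $\pi$, or $-\infty$ if there is none. We call $(G',T)$ a \emph{$k$-linkage-mimicking network} of $(G,T)$ if $\lambda_{G'}(\pi)=\lambda_G(\pi)$ for every pattern $\pi$ with at most $k$ entries.

\begin{theorem}[Linkage-mimicking network]\label{thm:main}
There is a deterministic polynomial-time algorithm with an NP oracle that, given a terminal network $(G,T)$ and an integer $k\ge\max\{2,|T|\}$, asks only queries of length $k^{O(\log k)}$ and decides whether $G-T$ contains a $k$-path. If it does not, the algorithm outputs an induced subgraph $G'$ on $k^{O(\log k)}$ vertices such that $(G',T)$ is a $k$-linkage-mimicking network of $(G,T)$.
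\end{theorem}

\paragraph{Applications to kernelization.}
The main consequence of Theorem~\ref{thm:main} is the following.

\begin{theorem}[Long paths and cycles]\label{thm:path}
\kpath\ and \kcycle\ admit deterministic Turing kernels of size $k^{O(\log k)}$.
\end{theorem}

\begin{corollary}\label{cor:wk}
If \kpath\ or \kcycle\ is \textnormal{WK[1]}-hard under polynomial parameter transformations, then every NP-complete problem in \textnormal{WK[1]} has a Turing kernel of size $k^{O(\log k)}$.
\end{corollary}

So, if the conjecture of~\cite{HKSWW15} extends to quasi-polynomial size, then their question has a negative answer and \kpath\ is strictly easier to preprocess than its multicolored version.

\paragraph{Our result: A superpolynomial lower bound.}
We do not obtain a polynomial Turing kernel. In fact, Theorem~\ref{thm:main} is false with a polynomial bound, even as a statement about existence.

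\begin{theorem}[Lower bound]\label{thm:lower}
For infinitely many $k$ there is a terminal network $(G,T)$ such that $|T|\le k$, the graph $G-T$ has no $k$-path, and every $k$-linkage-mimicking network of $(G,T)$ has $k^{\Omega(\log\log k/\log\log\log k)}$ vertices.
\end{theorem}

\paragraph{Related work.}
Finding a piece with a small boundary, querying the oracle on it and shrinking it is the framework of Jansen~\cite{Jan17}. Our reduction rule combines two known ideas. Keeping only the best few pieces for each pair of boundary vertices appears in Bodlaender, Jansen and Kratsch~\cite{BJK13}. Enumerating the patterns of a piece that a solution enters only a few times is the rule of Jansen, Pilipczuk and Wrochna~\cite{JPW19}, who also allow a large set of additional boundary vertices. The use of depth-first search to find a long path or a separating cycle goes back at least to Bodlaender~\cite{Bod93} and Birmel\'e~\cite{Bir03}. Joining two cycles by many disjoint paths is a standard step in the study of longest cycles.

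The new ingredient is Lemma~\ref{lem:structure}. It shows that the rule applies in \emph{every} graph of size $k^{\Omega(\log k)}$ with no $k$-path.

\section{Technical overview}\label{sec:overview}

If depth-first search does not find a $k$-path, its forest has depth less than $k$. A union of sibling subtrees, which we call a \emph{region}, then has fewer than $2k$ neighbors. A solution can cross this boundary in exponentially many ways, so we cannot list them all.

\paragraph{Crowded regions.}
We look for a region $R$ that contains many disjoint large sets, called \emph{cells}, each with a constant number of neighbors \emph{inside $R$}. A cell may have any number of neighbors outside $R$. A piece of the solution that enters and leaves a cell through the boundary of $R$ can be moved to another cell that is at least as good. In a typical cell this leaves a constant number of pieces. These have polynomially many patterns, so some vertex of the cell is never needed.

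\paragraph{Growing combs.}
Suppose that no region has many cells. Then every large connected set is joined by many disjoint paths to one fixed set of polynomial size. Among polynomially many such sets, two use the same endpoints, and so they are well connected to each other. We would like to apply this to two long cycles and merge them into a longer one. After $O(\log k)$ rounds this would give a $k$-path.

The difficulty is that a long cycle may sit inside a small set with few neighbors, where nothing connects it to the other cycles. We therefore measure a cycle by the number of disjoint paths that lead from it to distinct large subtrees. A cycle with many such \emph{teeth} cannot be cut off in this way, and merging two cycles keeps most teeth of both. Each round costs a factor $k^{O(1)}$ in the size of the region.

\paragraph{Organization of the paper.}
Section~\ref{sec:prelims} fixes notation. Section~\ref{sec:outline} derives Theorem~\ref{thm:main} from two lemmas, which are proved in Sections~\ref{sec:crowded} and~\ref{sec:uncrowded}. Section~\ref{sec:applications} contains the applications, and Section~\ref{sec:lower} the lower bound.

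\section{Preliminaries}\label{sec:prelims}

Graphs are finite, simple and undirected, and logarithms are to base $2$ unless marked otherwise. For $A\subseteq V(G)$, the set $N(A)$ consists of the vertices outside $A$ that have a neighbor in $A$. We use Menger's theorem in this form: the maximum number of vertex-disjoint $A$--$B$ paths equals the minimum size of a vertex set meeting all $A$--$B$ paths. That set may intersect $A\cup B$.

By prefix search, an NP oracle finds a witness for an NP property using polynomially many queries. Each query has length polynomial in the instance being searched.

In the rest of this section and in Sections~\ref{sec:outline}--\ref{sec:uncrowded}, we have $k\ge\max\{2,|T|\}$, and $F$ is a depth-first search forest of $G-T$ whose root-to-leaf paths have fewer than $k$ vertices. Every edge of $G-T$ joins a vertex to one of its ancestors. For a vertex $x$, the \emph{subtree} $F_x$ is the set consisting of $x$ and its descendants. It induces a connected graph. The roots of $F$ are regarded as siblings.

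\begin{definition}[Region]
A \emph{region} is a nonempty union of subtrees $F_x$ whose roots $x$ are siblings.
\end{definition}

A region $R$ is closed under descendants, and the components of $G[R]$ are the subtrees that form it. Its neighbors are terminals or common ancestors of these subtrees, so $|N(R)|<2k$.

We will use the following \emph{grouping} observation. Disjoint sets of size less than $m$ with total size at least $2qm$ yield $q$ disjoint groups, each of total size at least $m$. Indeed, a group filled greedily has total size less than $2m$.

\begin{lemma}[Splitting a region]\label{lem:split}
Let $q,m\ge1$. A region $R$ with $|R|\ge3kq^2m$ contains $q$ disjoint regions, each with at least $m$ vertices.
\end{lemma}

\begin{proof}
Let $H:=\{x\in R:|F_x|\ge m\}$. If at least $q$ vertices of $H$ have no child in $H$, take their subtrees. Otherwise $|H|+1\le kq$. The set $R\setminus H$ is a union of at most $|H|+1$ regions, each formed by subtrees with fewer than $m$ vertices. One of these regions has at least $(3kq^2m-kq)/(kq)\ge2qm$ vertices. Group its subtrees.
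\end{proof}

\section{Proof of Theorem~\ref{thm:main}: formal components and outline}\label{sec:outline}

We make no attempt to optimize constants. Set
\[
 h:=512k(2k+128)^{512}+1,\qquad M:=8k^4+1,\qquad Q:=130(kM)^{129},\qquad \gamma:=3kQ^2 .
\]
All four numbers are polynomial in $k$. Further set
\[
 \bound(k):=4hM\cdot\gamma^{1+\lceil\log_{1.4}k\rceil}=k^{O(\log k)} .
\]

\begin{definition}[Cells and crowded regions]
A \emph{cell} of a region $R$ is a set $P\subseteq R$ with $|P|\ge h$ and $|N(P)\cap R|\le128$. A cell need not be connected. The region $R$ is \emph{crowded} if it has $M$ pairwise disjoint cells.
\end{definition}

\begin{definition}[Irrelevant vertex]
A vertex $v\notin T$ is \emph{irrelevant} if, for every linkage of length at most $k^2$ in $(G,T)$, there is a linkage in $(G-v,T)$ with the same pattern and at least the same length.
\end{definition}

\begin{lemma}[Crowded case]\label{lem:rule}
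Let $R$ be a region such that $G[R]$ has no $k$-path. Given $M$ disjoint cells of $R$, one can find an irrelevant vertex in time polynomial in $|R|+k$ using an NP oracle.
\end{lemma}

\begin{lemma}[Main technical lemma]\label{lem:structure}
Let $R_0$ be a region such that $|R_0|\ge\bound(k)$ and $G[R_0]$ has no $k$-path. Then some region $R\subseteq R_0$ is crowded.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $B:=\bound(k)$. While $|V(G)\setminus T|>B$, perform the following steps.
\begin{enumerate}
\item Compute a depth-first search forest of $G-T$. If it has a root-to-leaf path on at least $k$ vertices, report a $k$-path and stop.
\item Find a region $R_0$ with $B\le|R_0|<2B$. To do so, take a deepest vertex $x$ with $|F_x|>B$ and collect subtrees of its children until they contain at least $B$ vertices. If there is no such $x$, collect whole trees instead.
\item Ask whether $G[R_0]$ has a $k$-path. If so, report it and stop.
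\item Use the oracle to find a region $R\subseteq R_0$ and $M$ disjoint cells of $R$. They exist by Lemma~\ref{lem:structure}, and they can be verified in time polynomial in $B$.
\item Find an irrelevant vertex by Lemma~\ref{lem:rule} and delete it.
\end{enumerate}
When the loop ends, ask whether the remaining graph minus $T$ has a $k$-path. Report it if so, and otherwise output the remaining graph.

Every reported path exists in the input graph. Conversely, a $k$-path is a linkage of length $k$ with the single type $(*,*)$. Deleting an irrelevant vertex thus leaves a path on at least $k$ vertices, so the decision is correct.

Suppose that there is no $k$-path. Then every linkage with at most $k$ strands has length less than $k^2$, in every iteration. Hence no deletion changes $\lambda(\pi)$ for a pattern $\pi$ with at most $k$ entries. The output has at most $B+k$ vertices.

All queries have length $B^{O(1)}=k^{O(\log k)}$. The loop runs only when $B<|V(G)|$, and each iteration deletes a vertex. The running time is therefore polynomial.
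\end{proof}

\section{The crowded case}\label{sec:crowded}

\begin{proof}[Proof of Lemma~\ref{lem:rule}]
Put $\Lambda:=N(R)\cup\{*\}$, so that $|\Lambda|\le2k$. In this proof we also speak of strands and linkages \emph{in a cell}. Their paths lie in the cell, and their labels are $*$ or vertices outside it.

\emph{Marking cells.}
For each $(a,b)\in\Lambda^2$, use the oracle to find a longest strand of type $(a,b)$ in each of the given cells. Among the cells that have such a strand, mark $2k^2$ whose strands are longest, or all of them if there are fewer. At most $8k^4$ cells are marked in total. Let $P$ be an unmarked cell, and put $E:=N(P)\cap R$. Then $|E|\le128$ and $N(P)\subseteq\Lambda\cup E$.

\emph{Marking vertices.}
There are at most $2(2k+128)^{512}$ patterns with at most $256$ entries and labels in $N(P)\cup\{*\}$. For each one that has a linkage in $P$, use the oracle to find a longest such linkage, and mark its vertices. As $G[R]$ has no $k$-path, each of these linkages has fewer than $256k$ vertices. Hence fewer than $h$ vertices are marked. Return an unmarked vertex $v\in P$.

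\emph{The vertex $v$ is irrelevant.}
Let $\mathcal L$ be a linkage of length at most $k^2$ in $(G,T)$. A \emph{pass} is a maximal subpath of a strand of $\mathcal L$ that lies in $P$. Its first label is the preceding vertex of the strand, or the first label of the strand if there is no preceding vertex. Its second label is defined symmetrically. Both labels lie in $N(P)\cup\{*\}$. Call the pass \emph{direct} if both lie in $\Lambda$.

Consider a direct pass of type $(a,b)$. Since $P$ is unmarked, $2k^2$ cells were marked for $(a,b)$, and each contains a strand of this type at least as long as the pass. The linkage $\mathcal L$ meets at most $k^2$ cells and has at most $k^2$ passes. We can therefore assign distinct cells to the direct passes, so that each assigned cell avoids $\mathcal L$ and was marked for the type of its pass. Replace every direct pass by the longest strand of its type in its cell. This gives a linkage with the same pattern and at least the same length. Its passes are exactly the non-direct passes of $\mathcal L$, with the same labels.

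Every remaining pass has a label in $E$. A vertex of $E$ is not a terminal, so it lies on at most one strand and labels at most two passes. Thus at most $256$ passes remain, and they form a linkage in $P$. Replace them by the marked linkage with the same pattern. The result has the same pattern as $\mathcal L$, is at least as long, and avoids $v$.
\end{proof}

\section{The case of no crowded region}\label{sec:uncrowded}

We now prove Lemma~\ref{lem:structure}.

\subsection{Anchored sets and combs}

\begin{definition}[Anchored set]
Let $R$ be a region. A set $K\subseteq R$ is \emph{$d$-anchored in $R$} if $G[K]$ is connected and the following holds. For every $X\subseteq R$ with $|X|\le d$, the components of $G[R]-X$ that meet $K$ have at least $h$ vertices in total.
\end{definition}

\begin{lemma}[Linking anchored sets]\label{lem:link}
Let $R$ be a region that is not crowded, let $d\le128$, and let $K_1,\ldots,K_Q$ be disjoint sets that are $d$-anchored in $R$. Then there is a set $I$ of $129$ indices such that, for all $i,j\in I$ and all $X\subseteq R$ with $|X|\le d/2$, the graph $G[R]-X$ has a $K_i$--$K_j$ path.
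\end{lemma}

\begin{proof}
Let $Y$ be the set of vertices $x\in R$ such that $F_x$ contains a cell of $R$. This set is closed under taking ancestors in $R$. The vertices of $Y$ with no child in $Y$ have disjoint subtrees, so there are fewer than $M$ of them. Hence $|Y|\le kM$. The components of $G[R]-Y$ are subtrees $F_x$ with $x\notin Y$, so none of them contains a cell.

At least $Q-kM\ge129(kM)^{129}$ of the sets $K_i$ avoid $Y$. Fix one of them. It is connected, so it lies in a component $D$ of $G[R]-Y$. We claim that $G[R]$ has $d+1$ disjoint $K_i$--$Y$ paths.

Otherwise some $X\subseteq R$ with $|X|\le d$ meets all $K_i$--$Y$ paths of $G[R]$. Let $P$ be the union of the components of $G[R]-X$ that meet $K_i$. Then $|P|\ge h$ and $N(P)\cap R\subseteq X$, so $P$ is a cell. Each of these components avoids $Y$ and meets $D$. Hence $P\subseteq D$, a contradiction.

The ends in $Y$ of the $d+1$ paths form one of at most $(kM)^{129}$ sets. Thus there are $129$ indices with the same set $Z$ of ends. Let $i,j$ be two of them and let $|X|\le d/2$. The set $X$ meets at most $d/2$ of the paths of $K_i$, and at most $d/2$ of the paths of $K_j$. As $|Z|=d+1$, there is $z\in Z$ such that both paths ending at $z$ avoid $X$. Their union contains the required path.
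\end{proof}

\begin{definition}[Comb]
A \emph{comb of order $s$} in a region $R$ consists of a cycle $C$ in $G[R]$ and $s$ disjoint paths in $G[R]$, called \emph{teeth}. The $i$th tooth runs from a vertex of $C$, its \emph{foot}, to a vertex $x_i$. The subtrees $F_{x_1},\ldots,F_{x_s}$ must be pairwise disjoint and have at least $h$ vertices each.
\end{definition}

A tooth may be a single vertex, and it may meet $C$ and the subtrees in further vertices. The feet are distinct, so $s\le|V(C)|$.

\begin{lemma}\label{lem:anchored}
The vertex set of the cycle of a comb of order at least $65$ in $R$ is $32$-anchored in $R$.
\end{lemma}

\begin{proof}
A set $X$ with $|X|\le32$ meets at most $32$ teeth and at most $32$ of the subtrees $F_{x_i}$. So for some $i$ it avoids both the $i$th tooth and $F_{x_i}$. Their union is connected, meets the cycle and has at least $h$ vertices.
\end{proof}

\subsection{The two main lemmas}

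In this subsection, $R_0$ is a region such that no region contained in it is crowded.

\begin{lemma}[The first comb]\label{lem:first}
Every region $R\subseteq R_0$ with $|R|\ge4hM\gamma$ contains a comb of order $65$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:split}, $R$ contains $Q$ disjoint regions with at least $4hM$ vertices each. Each of them contains a subtree with at least $2h$ vertices. Indeed, otherwise its components could be grouped into $M$ disjoint sets of size at least $2h$. These sets would have no neighbors in that region, which would then be crowded.

Since $h\ge128$, a subtree with at least $2h$ vertices is $128$-anchored in $R$. Lemma~\ref{lem:link} therefore gives disjoint subtrees $F_{x_1},\ldots,F_{x_{129}}$ of size at least $2h$ such that no set of at most $64$ vertices separates two of them in $G[R]$. In particular, they lie in one component of $G[R]$. Put $W:=\{x_1,\ldots,x_{129}\}$.

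Let $v\in R$ be a deepest vertex with $|F_v\cap W|\ge65$, and put
\[
 D:=\{v\}\cup\bigl(N(F_v)\cap R\bigr).
\]
A component of $G[R]-D$ is either the subtree of a child of $v$ or disjoint from $F_v$. In both cases it contains at most $64$ vertices of $W$.

We claim that $G[R]$ has $65$ disjoint $D$--$W$ paths. Otherwise a set $X$ with $|X|\le64$ meets all $D$--$W$ paths of $G[R]$. At least $65$ of the subtrees $F_{x_i}$ avoid $X$, and they all lie in one component of $G[R]-X$. This component meets $W$, so it avoids $D$. It is thus contained in a component of $G[R]-D$, although it has at least $65$ vertices of $W$. This proves the claim.

In particular $|D|\ge65$. All vertices of $D\setminus\{v\}$ are ancestors of $v$. Let $u$ be the highest of them, and let $y\in F_v$ be a neighbor of $u$. The $u$--$y$ path of $F$ lies in $R$ and contains $D$. With the edge $yu$ it forms a cycle, and the $65$ paths are teeth for this cycle.
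\end{proof}

\begin{lemma}[Merging combs]\label{lem:merge}
Let $s\ge65$ and $m\ge1$ be integers. Suppose that every region in $R_0$ with at least $m$ vertices contains a comb of order $s$. Then every region $R\subseteq R_0$ with $|R|\ge\gamma m$ contains a comb of order at least $1.4s$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:split}, $R$ contains $Q$ disjoint regions, each with a comb of order $s$. Their cycles are $32$-anchored in $R$ by Lemma~\ref{lem:anchored}. By Lemma~\ref{lem:link}, two of these cycles, say $C_1$ and $C_2$, cannot be separated in $G[R]$ by $16$ vertices. So they are joined by $17$ disjoint paths in $G[R]$, and we may assume that these paths meet $C_1\cup C_2$ only in their ends.

Divide the vertices of each cycle into four arcs, each containing at most $\lceil s/4\rceil$ feet. There are $16$ pairs of arcs. Hence two of the $17$ paths start in the same arc of $C_1$ and end in the same arc of $C_2$. From each cycle, remove the edges and inner vertices of the subpath of that arc between the two ends. What remains of $C_1$ and $C_2$ forms, with the two paths, a cycle $C$.

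The cycle $C$ contains at least
\[
 2s-2\lceil s/4\rceil\ge(3s-3)/2\ge1.4s
\]
of the original feet. The two combs lie in disjoint regions. So the teeth with these feet are pairwise disjoint, and so are their subtrees. They form a comb with $C$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:structure}]
Suppose that no region in $R_0$ is crowded. By Lemmas~\ref{lem:first} and~\ref{lem:merge} and induction on $j\ge0$, every region in $R_0$ with at least $4hM\gamma^{1+j}$ vertices contains a comb of order at least $65\cdot1.4^j$. Taking $j=\lceil\log_{1.4}k\rceil$, we find a comb of order at least $k$ in $R_0$. Its cycle contains a $k$-path, a contradiction.
\end{proof}

\section{Kernelization applications}\label{sec:applications}

We use a theorem of Dirac~\cite{Dir52}: a $2$-connected graph containing a path with $\ell$ edges contains a cycle with at least $\sqrt{2\ell}$ edges.

\begin{proof}[Proof of Theorem~\ref{thm:path}]
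We may assume $k\ge3$. For \kpath, apply Theorem~\ref{thm:main} with $T=\emptyset$.

For \kcycle, consider every $2$-connected block $D$ of the input graph and every vertex $t$ of $D$. Apply Theorem~\ref{thm:main} to $(D,\{t\})$ with parameter $k^2$. If $D-t$ has a path on $k^2$ vertices, then $D$ has a cycle of length at least $\sqrt{2k^2-2}\ge k$, and we answer yes.

Otherwise we obtain a mimicking network on $k^{O(\log k)}$ vertices. Ask the oracle whether it has a strand of type $(t,t)$ on at least $k-1$ vertices. This holds if and only if $D$ has a cycle through $t$ on at least $k$ vertices. Answer yes if it holds for some $D$ and $t$, and no otherwise.

Finally, both problems are NP-complete, since they include the Hamiltonian path and Hamiltonian cycle problems. Every query can thus be replaced by an instance of the problem itself, of polynomially larger size and with parameter at most its number of vertices.
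\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wk}]
Transform an instance with parameter $k$ into an instance of \kpath\ or \kcycle\ with parameter $k^{O(1)}$, and apply Theorem~\ref{thm:path}. The queries have size $k^{O(\log k)}$. By NP-completeness, they can be translated back into the original problem with a polynomial increase in size.
\end{proof}

\section{A lower bound for linkage-mimicking networks}\label{sec:lower}

We construct a network that stores a large table. The pattern specifies an address. Some strands block every branch except the addressed one, and this forces the other strands into a smaller network of the same kind.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Fix an integer $J\ge2$. Put $n:=J^{J+3}$ and $k:=2^{15n}$. For $1\le j\le J$, put $f_j:=J^{j+2}$ and $D_j:=n/f_j$. Let $\mathcal T_j$ be the complete $2^{f_j}$-ary tree of depth $D_j$. It has $2^n$ leaves.

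\paragraph{Construction.}
We define graphs $\Gamma_j$, each with an ordered list of $p_j$ \emph{entries}. The graph $\Gamma_0$ is a single vertex, which is its only entry. For $j\ge1$, build $\Gamma_j$ as follows.
\begin{enumerate}
\item Take $p_{j-1}$ disjoint copies of $\mathcal T_j$, called \emph{lanes}. Write $(i,y)$ for the node $y$ of lane $i$.
\item For each leaf $z$ of $\mathcal T_j$, add a copy of $\Gamma_{j-1}$, and join its $i$th entry to $(i,z)$ for every $i$.
\item Add $p_{j-1}D_j(2^{f_j}-1)$ \emph{hubs}, each adjacent to all non-root vertices of all lanes.
\end{enumerate}
The entries of $\Gamma_j$ are the roots of the lanes and the hubs.

The graph $G$ consists of $\Gamma_J$ and the following terminals.
\begin{itemize}
\item For each entry $e$ of $\Gamma_J$, there is a terminal $t_e$ adjacent only to $e$.
\item For each $j\ge1$, each $i\le p_{j-1}$ and each non-root node $y$ of $\mathcal T_j$, there is a terminal $a_{j,i,y}$ adjacent to $(i,y)$ in every copy of $\Gamma_j$.
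\item There is a terminal $a_0$ adjacent to every copy of $\Gamma_0$.
\end{itemize}

An \emph{address} in $\Gamma_j$ is a sequence $z=(z_j,\ldots,z_1)$, where $z_i$ is a leaf of $\mathcal T_i$. It specifies a copy of $\Gamma_0$. We let it assign a \emph{target} terminal to every entry. The entry of $\Gamma_0$ has target $a_0$. For $j\ge1$, the root of lane $i$ has the target that $(z_{j-1},\ldots,z_1)$ assigns to the $i$th entry of $\Gamma_{j-1}$. The hubs receive, bijectively, the terminals $a_{j,i,y}$ such that $y$ is not on the path from the root to $z_j$ but its parent is.

\begin{claim}\label{claim:address}
Fix a copy of $\Gamma_j$ and an address $z$ in it. The copy contains disjoint paths from all its entries to neighbors of their targets. In every such system, the path with target $a_0$ ends at the copy of $\Gamma_0$ with address $z$.
\end{claim}

\begin{proof}
We use induction on $j$, and the case $j=0$ is trivial. For existence, join each hub by an edge to the neighbor of its target. Follow every lane down to $z_j$, and continue by induction in the copy of $\Gamma_{j-1}$ at $z_j$.

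Now consider any system. The paths that start at hubs use all hubs. They also use every vertex $(i,y)$ such that $a_{j,i,y}$ is a target, since that terminal has no other neighbor in this copy.

The path from the root of lane $i$ must end in a copy of $\Gamma_{j-1}$, and it avoids the vertices just listed. It therefore descends to $(i,z_j)$ and moves to the $i$th entry of the copy at $z_j$. All entries of that copy are then in use, so no path can leave it. The remaining parts of these paths form a system in that copy, and induction applies.
\end{proof}

\paragraph{The parameter.}
We have $p_j\le p_{j-1}D_j2^{f_j}$ and $\log D_j\le J\log J\le f_j$. Hence
\[
 \log p_j\le2(f_1+\cdots+f_j)\le4f_j
 \qquad\text{and}\qquad
 \log(p_{j-1}+1)\le5f_j/J .
\]
In particular $p_J\le2^{2n}$, and $|T|\le1+2^{2n}+J\cdot2^{3n+1}\le k$.

Let $L_j$ be the number of vertices of a longest path in $\Gamma_j$. Suppose that deleting $x$ vertices from a graph leaves only paths on fewer than $\ell$ vertices. Then the paths of the graph have fewer than $(x+1)\ell$ vertices.

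Apply this first to the hubs of $\Gamma_j$, of which there are fewer than $p_j$. Then apply it to the depths $0,\ldots,D_j$ of the lanes in turn. At each depth, a component of the remaining graph has at most $p_{j-1}$ lane vertices of that depth. This gives
\[
 L_j+1\le p_j\,(p_{j-1}+1)^{D_j+1}(L_{j-1}+1).
\]
Since $L_0=1$ and $D_j+1\le2n/f_j$, we obtain
\[
 \log(L_J+1)\le1+\sum_{j=1}^J\Bigl(4f_j+\frac{10n}{J}\Bigr)\le1+14n\le\log k .
\]
Thus $G-T$ has no $k$-path.

\paragraph{Counting.}
For an address $z$ in $\Gamma_J$, let $\pi_z$ be the pattern that pairs each $t_e$ with the target of $e$. It has $p_J\le k$ entries. For a set $U$ of addresses, obtain $G_U$ from $G$ by deleting the edges from $a_0$ to the copies of $\Gamma_0$ whose address is not in $U$. By Claim~\ref{claim:address}, $G_U$ has a linkage with pattern $\pi_z$ if and only if $z\in U$.

There are $2^{nJ}$ addresses, and different sets $U$ need different mimicking networks. Up to renaming non-terminals, there are at most $2^{m^2}$ graphs that contain $T$ and have at most $m$ vertices. So for some $U$, every mimicking network of $(G_U,T)$ has at least $2^{nJ/2}=k^{J/30}$ vertices. Finally, $\log\log k=\Theta(J\log J)$, and hence $J=\Theta(\log\log k/\log\log\log k)$.
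\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

Graphs without long paths have linkage-mimicking networks of size $k^{O(\log k)}$, and these give quasi-polynomial Turing kernels for \kpath\ and \kcycle\ on all undirected graphs.

The existence of a polynomial Turing kernel remains open. By Corollary~\ref{cor:wk}, a WK[1]-hardness proof would have unexpected algorithmic consequences. By Theorem~\ref{thm:lower}, a polynomial bound cannot come from networks that preserve all patterns. That theorem does not exclude a reduction that changes the pairing of the boundary vertices while keeping the solution a single path.

Two further questions are the correct exponent for linkage-mimicking networks, between $\log\log k/\log\log\log k$ and $\log k$, and the case of directed graphs, where our arguments do not apply.

\end{document}
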